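\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\la}{\longrightarrow}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[General elephants in positive and mixed characteristic]
{General elephants of three dimensional extremal neighborhoods in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Reid's general elephant conjecture for three dimensional extremal neighborhoods in positive and mixed
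characteristic. Let $f\colon Y\la X$ be a $K$-negative birational contraction of an excellent terminal threefold,
with fibers of dimension at most one. Suppose that $Y$ is Cohen--Macaulay, which is automatic unless the residue
characteristic is $2$, $3$ or $5$. Then the generic member of $|-K_Y|$ and its image in $X$ have Du Val
singularities. Over an algebraically closed field the same holds for the general member. The proof does not use
any classification of terminal singularities.
\end{abstract}

\maketitle

\section{Introduction}

A birational map between three dimensional Mori fiber spaces is a composition of Sarkisov links~\cite{Cor95}, and
to compute with these links one must know the local structure of the contractions that appear in them. The
flipping contractions and the contractions of a divisor to a curve are described locally by \emph{extremal
neighborhoods} $C\subset Y\stackrel{f}{\la}X\ni 0$. Here $Y$ is terminal, $-K_Y$ is $f$-ample and
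$C=f^{-1}(0)$ is a curve.

Their study rests on Reid's general elephant conjecture~\cite{Rei87}, which predicts that the general member of
$|-K_Y|$ has Du Val singularities. Over $\mathbb{C}$ and for irreducible $C$ this was proved by Mori~\cite{Mor88}
and by Koll\'ar and Mori~\cite{KM92}. Mori and Prokhorov~\cite{MP21},~\cite{MP24} have studied reducible $C$, and
Kawakita~\cite{Kaw03},~\cite{Kaw05} treated contractions of a divisor to a point; see~\cite{Pro21} for a survey.
The Du Val member is the starting point of Tziolas's classification of divisorial neighborhoods over $cA_n$
points~\cite{Tzi05} and of Ducat's work on singular centers~\cite{Duc16}.

All of this work is in characteristic zero. The threefold minimal model program is now available in positive and
mixed characteristic~\cite{HX15},~\cite{BMP23}, but its construction says little about the structure of the
steps. The closest explicit results that we know are those of Koll\'ar on smooth threefolds~\cite{Kol91} and of
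Kawamata on semistable threefolds~\cite{Kwm94}. The proof in~\cite{KM92} does not carry over. It is a case by
case analysis based on the list of complex terminal singularities and on their index one covers, which may be
inseparable in characteristic $p$.

In this paper we prove the conjecture for extremal neighborhoods over an arbitrary excellent base. \emph{If $Y$ is
Cohen--Macaulay, then the generic member of $|-K_Y|$ and its image in $X$ are normal with Du Val singularities}
(Theorem~\ref{main}). The characteristic is arbitrary and may be mixed, the residue field may be imperfect, and
$C$ may be reducible. \emph{For varieties over an algebraically closed field the same holds for the general
member} (Theorem~\ref{general}). In characteristic $p$ this is a stronger statement and it needs a separate
argument. The Cohen--Macaulay condition is automatic unless the residue characteristic is $2$, $3$ or $5$, where
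it can fail by Totaro's examples~\cite{Tot24}. We make no claim when it fails, and we do not treat contractions of
a divisor to a point.

The method is the following. Let $S\subset X$ be the image of the generic member, $S'$ its minimal resolution,
and $P$ the exceptional part of the divisor on $S'$ of a general function vanishing at $0$. The system $|-K_Y|$
induces a divisor $D$ on $S'$. The base $X$ is Cohen--Macaulay, so every section of $D$ on $S-\{0\}$ lifts to $Y$
and therefore has no poles on $S'$. From this and Riemann--Roch we get
\[
\chi(\sheaf_P)\geq (D-K_{S'})\cdot P .
\]
By adjunction the right hand side is the sum of a term coming from $-K_Y$ and a term coming from the
discrepancies of $Y$, and so it is positive. A Gorenstein surface singularity with $\chi(\sheaf_P)>0$ is Du Val.

This last fact belongs to the theory of $p_g$-ideals of Okuma, Watanabe and Yoshida~\cite{OWY16}, and over an
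algebraically closed field it is essentially in~\cite[\S 4]{Oku17}. The condition on $D$ is the one satisfied by
Kahn's full sheaves~\cite{Kah89}. The comparison of $H^1$'s in Lemma~\ref{inequality} was suggested by Konno's
work on fixed loci of canonical systems~\cite{Kon08}.

Section~3 deals with the Cohen--Macaulay condition, and Sections~4 and~5 contain the two theorems. In Section~6 we
give applications. The module $H^0(-K_Y)$ has at most three generators (Corollary~\ref{three}). Extremal
neighborhoods are globally $F$-regular if $p>5$, and the log canonical pair on which the method of~\cite{Tzi05}
depends exists in every characteristic (Corollary~\ref{frobenius}). The generic member of any complete linear
system on $X$ has a normalization with rational singularities (Corollary~\ref{bertini}). Finally, the method
applies to conic bundles over a regular base (Theorem~\ref{conic}).

\section{Terminology, Notations.}

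All schemes are excellent and have a dualizing complex. For singularities we follow~\cite{Kol13}. A surface is
called \emph{Du Val} if it is normal, Gorenstein and canonical. Equivalently, its points are regular or rational
double points. The empty surface is allowed.

\begin{definition}
An extremal neighborhood is a projective birational morphism $f\colon Y\la X=\Spec R$ such that:
\begin{enumerate}
\item $(R,\m,k)$ is a normal local domain of dimension three, with closed point $0$.
\item $Y$ is normal and has terminal singularities.
\item $C=f^{-1}(0)$ has dimension at most one.
\item $-K_Y$ is $f$-ample.
\end{enumerate}
\end{definition}

We do not require $Y$ to be $\mathbb{Q}$-factorial, and $f$ may be an isomorphism. Put $U=X-\{0\}$ and
$Y^{\circ}=Y-C$.

\begin{lemma}\label{punctured}
$U$ is regular, and $Y^{\circ}\la U$ is the blow up of a finite set of closed points of $U$.
\end{lemma}

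\begin{proof}
The local rings of $Y^{\circ}$ are terminal of dimension at most two, and hence
regular~\cite[Theorem 2.29]{Kol13}. Localize at a closed point $x$ of $U$. An exceptional curve $E$ over $x$ has
$K\cdot E<0$ and $E^2<0$. It is therefore an exceptional curve of the first kind, with $E^2=-h^0(\sheaf_E)$. If
two such curves meet, then $E_1\cdot E_2$ is a positive multiple of both $h^0(\sheaf_{E_1})$ and
$h^0(\sheaf_{E_2})$. This gives $(E_1+E_2)^2\geq 0$, which is impossible. Hence there is at most one curve over
$x$, and Castelnuovo's criterion~\cite[Theorem 27.1]{Lip69} gives the lemma.
\end{proof}

Let $\Gamma\subset X$ be the closure of this finite set. It is a reduced curve, the \emph{center} of $f$, and it
is empty in the flipping case. Since $C$ has codimension at least two in $Y$,
\[
M:=H^0(Y,\sheaf_Y(-K_Y))=H^0(Y^{\circ},\omega_{Y^{\circ}}^{-1})=H^0(U,I_{\Gamma}\otimes\omega_U^{-1}).
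\]
Since $U$ is quasi-affine, $M$ generates $\sheaf_Y(-K_Y)$ on $Y^{\circ}$.

Choose generators $s_1,\ldots,s_n$ of $M$, and let $R(t)$ be the localization of $R[t_1,\ldots,t_n]$ at the prime
generated by $\m$. It is a three dimensional local ring, faithfully flat over $R$, with infinite residue field. A
subscript $t$ will denote base change to $R(t)$. The closed point of $X_t$ is again called $0$.

\begin{definition}
The generic member of $|-K_Y|$ is the zero divisor $S_Y\subset Y_t$ of $s=\sum t_is_i$. We write $S\subset X_t$
for the zero divisor of $s$ as a section of $\sheaf_{X_t}(-K_{X_t})$.
\end{definition}

Let $V\la X$ be a birational morphism, with $V$ integral, such that the fractional ideal $M$ generates an
invertible sheaf $\M_V$ on $V$. Let $S_V\subset V_t$ be the zero scheme of $s$ as a section of $\M_V$. Where $s_i$
generates $\M_V$, the equation $s=0$ can be solved for $t_i$. Therefore:
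\begin{equation}\label{generic}
\begin{array}{c}
\text{every local ring of $S_V$ is a localization of a polynomial ring}\\
\text{over a local ring of $V$.}
\end{array}
\end{equation}
In particular $S_V$ is integral or empty, it has no component over a proper closed subset of $V$, and it is
regular if $V$ is.

It follows that $S-\{0\}$ is regular away from $\Gamma$. At a generic point $x$ of $\Gamma$ we have
$M_x\cong\m_x$, so $s$ has order one there. Hence $S-\{0\}$ is regular, and
$S_Y\cap Y_t^{\circ}\la S-\{0\}$ is an isomorphism.

\section{The Cohen--Macaulay condition.}

If the characteristic of $k$ is not $2$, $3$ or $5$, then $Y$ is Cohen--Macaulay. For perfect residue fields of
characteristic $p>5$ this is proved in~\cite{BK23}, and for imperfect ones in~\cite{Bhu25}. In characteristic zero
it follows from the vanishing theorems of~\cite{Mur21}, as explained in~\cite[\S 3]{BK23}. We will need the same
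property for the base.

\begin{proposition}\label{CM}
Let $f\colon Y\la X$ be an extremal neighborhood. If $Y$ is Cohen--Macaulay, then so is $X$.
\end{proposition}

\begin{corollary}\label{gorenstein}
Suppose that $Y$ is Cohen--Macaulay. Let $s$ be a nonzero element of $M$ or of $M_t$, and let $S$ and $S_Y$ be its
zero divisors.
\begin{enumerate}
\item $S$ and $S_Y$ are Gorenstein, and their dualizing sheaves are generated by the residue $\theta$ of $1/s$.
\item If $S$ is Du Val and $S_Y$ has no $f$-exceptional component, then $S_Y$ is Du Val and $S_Y\la S$ is crepant.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Proposition~\ref{CM}]
Let $\mathcal{F}=\sheaf_Y(iK_Y)$, where $i=0$ or $1$. This is a Cohen--Macaulay sheaf, and $H^2_C(Y,\mathcal{F})$
is the Matlis dual of $H^1(Y,\sheaf_Y((1-i)K_Y))$.

\medskip
\textbf{Claim:} $H^2_C(Y,\mathcal{F})=0$.
\medskip

If $k$ has characteristic zero, this is relative Kawamata--Viehweg vanishing~\cite{Mur21}. In residue
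characteristic $p$ we use Bhatt's vanishing theorem in the form of~\cite[Theorem C]{BMP23}. It says the following.
Let $Y'$ be an integral scheme, proper over $R$, and let $\mathcal{L}$ be a big and semiample line bundle on $Y'$.
Then for $j<\dim Y'$, every class in the $j$-th cohomology of $\mathcal{L}^{-1}$ with supports in the closed fiber
is killed by a finite cover of $Y'$.

Choose a finite cover $g\colon Y'\la Y$ on which $g^{\ast}K_Y$ is Cartier. Then $-ig^{\ast}K_Y$ is semiample, and
it is big because $Y'$ is generically finite over $X$. So a given class $\xi\in H^2_C(Y,\mathcal{F})$ is killed by
some finite cover $h\colon Y''\la Y$, and we may take $Y''$ normal.

Since $\mathcal{F}$ is Cohen--Macaulay, its Cousin complex gives an inclusion
\[
H^2_C(Y,\mathcal{F})\subset\bigoplus_{\eta}H^2_{\eta}(\mathcal{F}_{\eta}),
\]
where $\eta$ runs over the generic points of the curves in $C$. The ring $\sheaf_{Y,\eta}$ is terminal of dimension
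two, and hence regular. Therefore $(h_{\ast}\sheaf_{Y''})_{\eta}$ is free over it and contains it as a direct
summand. It follows that $\xi$ vanishes at every $\eta$, and the claim is proved.

The case $i=1$ of the claim gives $H^1(Y,\sheaf_Y)=0$. The fibers of $f$ have dimension at most one, so
$Rf_{\ast}\sheaf_Y=\sheaf_X$. The case $i=0$ now gives $H^2_{\m}(R)=H^2_C(Y,\sheaf_Y)=0$. Since $R$ is normal of
dimension three, it is Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gorenstein}]
We omit the subscript $t$. In the exact sequence
\[
0\la\omega_X\stackrel{s}{\la}\sheaf_X\la\sheaf_S\la 0
\]
the first two terms are maximal Cohen--Macaulay, so $S$ is Cohen--Macaulay. Applying
$\mathcal{H}om(-,\omega_X)$ gives $\omega_S\cong\sheaf_X/s\omega_X=\sheaf_S$, and the image of $1$ is the residue
of $1/s$. The same argument applies on $Y$. This proves $(1)$.

For $(2)$, let $g\colon\widetilde S\la S_Y$ be a resolution and $\nu\colon S^{\nu}\la S_Y$ the normalization. Then
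\[
g_{\ast}\omega_{\widetilde S}\subset\nu_{\ast}\omega_{S^{\nu}}\subset\omega_{S_Y}=\sheaf_{S_Y}\cdot\theta .
\]
Since $S$ is Du Val, $\theta$ is regular on $\widetilde S$, and both inclusions are equalities. The second equality
makes $\sheaf_{S_Y}$ a module over $\nu_{\ast}\sheaf_{S^{\nu}}$, so $S_Y$ is normal. The first then says that $S_Y$
is canonical. The map $S_Y\la S$ is crepant by $(1)$.
\end{proof}

\section{Singularities of the generic member of $|-K_Y|$.}

\begin{theorem}\label{main}
Let $C\subset Y\stackrel{f}{\la}X\ni 0$ be an extremal neighborhood. If the residue characteristic is $2$, $3$ or
$5$, assume that $Y$ is Cohen--Macaulay. Then the generic member $S_Y$ of $|-K_Y|$ and its image $S$ are Du Val,
and $S_Y\la S$ is crepant.
\end{theorem}

The following example shows that terminal cannot be replaced by canonical.

\medskip
\textbf{Example.} Let $Y=X$ be the isolated complex quotient singularity $\frac19(2,5,8)$, which is canonical by
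the Reid--Tai criterion. The sections of $-K_X$ are the semi-invariants of weight $6$. There are none of degree
less than three, and those of degree three are spanned by $x^3$, $y^3$, $z^3$ and $xyz$. Hence $S$ is a quotient,
\'etale in codimension one, of a simple elliptic singularity. It is not Du Val.
\medskip

The proof of the theorem uses two lemmas on surfaces. In both, $S$ is the spectrum of a two dimensional normal
local ring which is not regular and has infinite residue field, and $S'\la S$ is the minimal resolution.
Intersection numbers are taken over the residue field, and $h^i$ denotes length. Choose $\varphi\in\m_S$ whose
order along every exceptional curve is as small as possible, and write
\[
\dv_{S'}(\varphi)=P+H,
\]
where $P$ is exceptional and $H$ has no exceptional component. Then $P$ contains every exceptional curve, and
$H^0(S',\sheaf(-P))=\m_S$. The scheme $H$ is finite over $S$ and hence affine. It meets the exceptional set,
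because $H\cdot P=-P^2>0$. By adjunction,
\begin{equation}\label{adjunction}
K_{S'}\cdot P+P^2=-2\chi(\sheaf_P).
\end{equation}

\begin{lemma}\label{inequality}
Let $D$ be a divisor on $S'$ such that every section of $\sheaf(D)$ over $S-\{0\}$ extends to $S'$. Then
\[
(D-K_{S'})\cdot P\leq\chi(\sheaf_P).
\]
\end{lemma}

\begin{proof}
Multiplication by $\varphi$ gives an exact sequence
\[
0\la\sheaf(D+P)\la\sheaf(D)\la\sheaf_H(D)\la 0 .
\]
Since $H$ is affine, it follows that $h^1(D)\leq h^1(D+P)$.

On the other hand $H^0(D)=H^0(D+P)$ by assumption. So the inclusion $\sheaf(D)\subset\sheaf(D+P)$ gives an exact
sequence of modules of finite length
\[
0\la H^0(\sheaf_P(D+P))\la H^1(D)\la H^1(D+P)\la H^1(\sheaf_P(D+P))\la 0 .
\]
Hence $\chi(\sheaf_P(D+P))=h^1(D)-h^1(D+P)\leq 0$. By Riemann--Roch and~\eqref{adjunction},
\[
\chi(\sheaf_P(D+P))=\chi(\sheaf_P)+D\cdot P+P^2=(D-K_{S'})\cdot P-\chi(\sheaf_P),
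\]
and the lemma follows.
\end{proof}

For the next lemma compare~\cite[\S 4]{Oku17}. We give a proof that is valid for any residue field.

\begin{lemma}\label{duval}
If $S$ is Gorenstein and $\chi(\sheaf_P)>0$, then $S$ is Du Val.
\end{lemma}

\begin{proof}
Let $Q=\sheaf_S/(\varphi)$. It is a one dimensional Gorenstein local ring; let $\n$ be its maximal ideal. Put
\[
Q'=H^0(\sheaf_H),\qquad I=H^0(\sheaf_H(-P)).
\]
The finite map $Q\la Q'$ is an isomorphism away from $\n$, and it is injective because $Q$ has depth one. Since $H$
and $P$ have no common component, $I$ is an ideal of $Q'$ of colength $H\cdot P=-P^2$.

The inclusion $\sheaf(-P)\subset\sheaf$ and the map $\varphi\colon\sheaf\la\sheaf(-P)$ give exact sequences
\begin{gather*}
0\la\sheaf_S/\m_S\la H^0(\sheaf_P)\la H^1(\sheaf(-P))\la H^1(\sheaf)\la H^1(\sheaf_P)\la 0,\\
0\la\n\la I\la H^1(\sheaf)\la H^1(\sheaf(-P))\la 0 .
\end{gather*}
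Therefore
\[
\chi(\sheaf_P)=1+h^1(\sheaf(-P))-h^1(\sheaf)=1-\length(I/\n).
\]
So the assumption implies that $\chi(\sheaf_P)=1$ and $I=\n$.

In particular $\n Q'\subset Q$. Hence $Q'/Q$ is contained in the socle of $H^1_{\n}(Q)$, which has length one
because $Q$ is Gorenstein. It follows that
\[
-P^2=\length(Q'/\n)\leq 2 .
\]
Now~\eqref{adjunction} gives $K_{S'}\cdot P=-2-P^2\leq 0$. But $K_{S'}$ is nef and $P$ contains every exceptional
curve. Hence $K_{S'}$ has degree zero on all of them. By negative definiteness $S'\la S$ is crepant, and $S$ is
Du Val.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~3 both $Y$ and $X$ are Cohen--Macaulay, and $S$ is Gorenstein. Since $S-\{0\}$ is regular, $S$ is
normal. By Corollary~\ref{gorenstein} it suffices to show that $S$ is Du Val. So we may assume that $S$ is
nonempty and not regular, and we use the notation $S'$, $P$, $H$ introduced above.

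Blow up the fractional ideal $\m M$ on $Y$. This does not change $Y^{\circ}$. By~\cite[Theorem 1.1]{CP19} the
result has a resolution which is an isomorphism over its regular locus. We get a proper birational morphism
$\pi\colon W\la Y$, an isomorphism over $Y^{\circ}$, such that $W$ is regular and both $\m$ and $M$ generate
invertible sheaves on $W$. The fiber of $W$ over $0$ is a divisor. All its components are $\pi$-exceptional,
because $\dim C\leq 1$. Since $Y$ is terminal,
\[
K_W=\pi^{\ast}K_Y+A,
\]
where $A$ is an effective $\mathbb{Q}$-divisor whose support is the whole fiber over $0$.

By~\eqref{generic}, $S_W$ is a resolution of $S$, and it is an isomorphism over $S-\{0\}$. Let
$\rho\colon S_W\la S'$ be the induced morphism. Let $D_W$ be a divisor with
$\sheaf(D_W)\cong\M_W|_{S_W}$, and put $D=\rho_{\ast}D_W$.

\medskip
\textbf{Claim:} Every section of $\sheaf(D)$ over $S-\{0\}$ is the restriction of an element of $M_t$, and it
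extends to $S'$.
\medskip

On $Y_t^{\circ}$ there is an exact sequence
\[
0\la\sheaf\stackrel{s}{\la}\sheaf(-K_Y)\la\sheaf_{S-\{0\}}(D)\la 0 .
\]
By Lemma~\ref{punctured} and Proposition~\ref{CM},
\[
H^1(Y_t^{\circ},\sheaf)=H^1(U_t,\sheaf)=H^2_{\m}(R)\otimes_RR(t)=0 .
\]
This proves the first assertion. An element of $M_t$ is a section of $\M_W$ on all of $W_t$. Its restriction to
$S_W$ lies in $H^0(S_W,D_W)\subset H^0(S',D)$, and the claim follows.

Let $L$ be the restriction of $\pi^{\ast}(-K_Y)$ to $S_W$, and let $A'=\rho_{\ast}(A|_{S_W})$. Then $L$ is nef over
$S$, and $A'$ is effective with support the whole exceptional set of $S'$. By adjunction,
\[
D_W-K_{S_W}\sim -K_W|_{S_W}\sim_{\mathbb{Q}}L-A|_{S_W}.
\]
Push this forward to $S'$ and intersect with $P$. Since $P+H$ is principal, $A'\cdot P=-A'\cdot H$. By the claim
and Lemma~\ref{inequality} we obtain
\[
\chi(\sheaf_P)\geq(D-K_{S'})\cdot P=L\cdot\rho^{\ast}P+A'\cdot H .
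\]
The first term on the right is nonnegative. The second is positive, because $H$ meets the exceptional set. Hence
$\chi(\sheaf_P)>0$, and $S$ is Du Val by Lemma~\ref{duval}.
\end{proof}

\textbf{Remark.} The first assertion of the claim also holds when $S$ is regular. So whenever $S$ is nonempty,
\begin{equation}\label{normalmodule}
N:=M_t/R(t)s=H^0(S-\{0\},\sheaf(D_W))
\end{equation}
is a reflexive $\sheaf_S$-module of rank one. If $S$ is not regular, then $N=H^0(S',D)$.

\section{Neighborhoods over an algebraically closed field.}

In characteristic $p$, the generic member of a linear system may be Du Val while every closed member is not even
normal. We now show that this does not happen for $|-K_Y|$.

In this section $k$ is algebraically closed, $X$ is a normal affine threefold over $k$, and $f\colon Y\la X$ is a
projective birational morphism whose localization at a closed point $0\in X$ is an extremal neighborhood. We shrink
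$X$ around $0$ when necessary. Let $\Lambda\subset M=H^0(Y,\sheaf_Y(-K_Y))$ be a finite dimensional subspace which
contains generators $s_1,\ldots,s_n$ of $M$, and also their products with a set of generators of the $k$-algebra
$\sheaf(X)$. A \emph{general member} of $|-K_Y|$ is the divisor of a general element of $\Lambda$.

\begin{theorem}\label{general}
If the characteristic of $k$ is $2$, $3$ or $5$, assume that $Y$ is Cohen--Macaulay. Then, over a neighborhood of
$0$, a general member of $|-K_Y|$ and its image in $X$ are Du Val, and the map between them is crepant.
\end{theorem}

\begin{proof}
We use the following theorem of Sato and Takagi~\cite[Main Theorem]{ST20}. A general hyperplane section of a
quasi-projective threefold over $k$ with canonical singularities is Du Val. In characteristic zero this is the usual
Bertini theorem.

Let $B\subset X\times\mathbb{P}^{n-1}$ be the blow up of the fractional ideal $M$. We do not normalize it. By the
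choice of $\Lambda$, the sections $\Lambda\subset H^0(B,\M_B)$ embed $B$ as a locally closed subvariety of a
projective space.

\medskip
\textbf{Claim:} Outside a finite set, $B$ is normal, Gorenstein and canonical, and $\M_B=\omega_B^{-1}$.
\medskip

We first work over $\Spec\sheaf_{X,0}$, with the generic members $S$ and $S_B$. Over the punctured spectrum $B$
coincides with $Y^{\circ}$, and the claim is clear there. If $S$ is empty, then $M$ is free and $B=X$, so there is
nothing more to prove. Suppose that $S$ is nonempty.

By~\eqref{generic}, $S_B$ is the closure of $S-\{0\}$ in $S\times\mathbb{P}^{n-1}$. So it is the blow up of the
module $N$ of~\eqref{normalmodule}. If $S$ is regular, then $N$ is free and $S_B=S$. Otherwise $N=H^0(S',D)$, and
$D$ is nef because it is the pushforward of a free divisor. By Theorem~\ref{main} the singularity of $S$ is
rational. By Lipman's theorems~\cite[Theorems 7.1, 12.1]{Lip69}, $\sheaf(D)$ is generated by its sections and the
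maps $N^{\otimes j}\la H^0(S',jD)$ are surjective. Therefore
\[
S_B=\Proj\bigoplus_{j\geq 0}H^0(S',jD)
\]
is normal and is dominated by $S'$. In either case $S_B$ is Du Val and crepant over $S$.

Let $b\in B$ be a point over $0$ which is not closed. Its closure is a subvariety of $\mathbb{P}^{n-1}_k$ of
positive dimension. The generic hyperplane section of this variety is nonempty, and its generic point is a point
$b'$ of $S_B$ over $b$. By~\eqref{generic}, $\sheaf_{S_B,b'}$ is the localization of a polynomial ring over
$\sheaf_{B,b}$ at the prime generated by $\m_b$. Normality and the Gorenstein property descend along this
extension. So does rationality, by flat base change applied to a resolution. Hence $B$ is normal, Gorenstein and
canonical at $b$.

Where $B$ is normal and Gorenstein, write $\omega_B\otimes\M_B=\sheaf_B(\Delta)$ as fractional ideals. The divisor
$\Delta$ is supported over $0$. By adjunction its restriction to $S_B$ is the divisor of the form $\theta$, which is
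zero because $S_B\la S$ is crepant. We have just seen that every prime divisor over $0$ is dominated by a curve of
$S_B$. Hence $\Delta=0$.

The locus in $B$ where the claim fails is closed, and we have shown that each of its components that meets the
fiber over $0$ is a point. The other components are removed by shrinking $X$. This proves the claim.

Now let $s\in\Lambda$ be general, and let $T_B\subset B$, $T_Y\subset Y$ and $T\subset X$ be its zero divisors.
Neither $T_B$ nor $T_Y$ has a component exceptional over $X$. The surface $T_B$ avoids the finite set of the claim,
and it is Du Val by the theorem of Sato and Takagi. Since $\M_B=\omega_B^{-1}$ along $T_B$, the residue $\theta$ of
$1/s$ generates $\omega_{T_B}$.

By Corollary~\ref{gorenstein}, $T$ is Gorenstein and $\theta$ generates $\omega_T$. By Bertini's theorem $T$ is
smooth away from $\Gamma\cup\{0\}$. It is also regular at the generic points of $\Gamma$, where $s$ has order one.
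Hence $T$ is normal. The proper birational map $T_B\la T$ is crepant, so $T$ is Du Val.
Corollary~\ref{gorenstein} now gives the assertions about $T_Y$.
\end{proof}

\section{Applications.}

Throughout this section $Y$ is assumed to be Cohen--Macaulay.

\subsection{Equations of the center.}

\begin{corollary}\label{three}
For every extremal neighborhood, $H^0(Y,\sheaf_Y(-K_Y))$ is generated by at most three elements. In particular, if
$K_X$ is Cartier, then $\Gamma$ is defined by at most three equations. If $X$ is regular and $\Gamma$ is nonempty,
then $\Gamma$ is a complete intersection or is defined by the maximal minors of a $2\times 3$ matrix.
\end{corollary}

\begin{proof}
If $S$ is empty, then $M$ is free. Otherwise the module $N$ of~\eqref{normalmodule} is maximal Cohen--Macaulay of
rank one over $\sheaf_S$, which has multiplicity at most two. Hence $N$ has at most two generators, and $M_t$ has at
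most three. The same holds for $M$, because $M_t/\m M_t=(M/\m M)\otimes_kk(t)$. If $K_X$ is Cartier, then
$M\cong I_{\Gamma}$. The last statement follows from the Hilbert--Burch theorem.
\end{proof}

Over $\mathbb{C}$, Ducat~\cite{Duc16} derived this format for $\Gamma$ from the general elephant conjecture.

\subsection{Frobenius splitting and the general member of $|\sheaf_Y|$.}

Part $(2)$ of the next corollary is, over $\mathbb{C}$, the first step of the classification in~\cite{Tzi05}. We
count a smooth point as being of type $A$.

\begin{corollary}\label{frobenius}
In the situation of Section~5, suppose that $k$ has characteristic $p>0$. Let $S_Y$ be a general member of $|-K_Y|$
and $S$ its image. Assume that $0\in S$; this excludes only the case where $Y=X$ is Gorenstein. Then the following
hold after shrinking $X$.
\begin{enumerate}
\item If $p>5$, or if $0\in S$ is of type $A$, then $X$ is strongly $F$-regular and $Y$ is globally $F$-regular.
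\item Suppose that $0\in S$ is of type $A$, and let $Z$ be the pullback to $Y$ of a general hyperplane section of
$X$ through $0$. Then $(Y,S_Y+Z)$ is log canonical.
\end{enumerate}
\end{corollary}

\begin{proof}
We use $F$-adjunction~\cite{Sch09}. Let $s$ be the section defining $S$, and let $q=p^e$. The section $s^{q-1}$ of
$\sheaf((1-q)K)$ defines a map $\Phi^e\colon F^e_{\ast}\sheaf\la\sheaf$, both on $X$ and on $Y$. It preserves the
ideal of $S$. The induced map on $S$ corresponds to $\theta^{1-q}$, and so it generates
$\Hom(F^e_{\ast}\sheaf_S,\sheaf_S)$. Both statements can be checked away from $0$, where $X$ and $S$ are smooth.

In case $(1)$ the surface $S$ is strongly $F$-regular at $0$, by Theorem~\ref{general} and~\cite{Har98}. Choose
$c\in\sheaf(X)$ vanishing on $\Gamma\cup\{0\}$ but not on $S$. Then there are $e$ and $u$ such that the restriction
of $\Phi^e(uc)$ to $S$ is a unit at $0$. Hence $\Phi^e(uc)$ is a unit on $X$, after shrinking. It follows that
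$\sheaf\la F^e_{\ast}\sheaf(\dv c)$ splits, both on $X$ and on $Y$. In both cases the complement of $\dv c$ is
smooth and affine. Now $(1)$ follows from~\cite[Theorem 3.9]{SS10}.

In case $(2)$ let $\varphi$ be the equation of the hyperplane section. The curve $S\cap(\varphi=0)$ is smooth or
has a node at $0$, and so it is $F$-pure. Restricting once more, we find $u$ such that $\Phi^1(u\varphi^{p-1})$ is a
unit. Thus $(Y,S_Y+Z)$ is $F$-pure, and it is log canonical by~\cite[Theorem 3.3]{HW02}.
\end{proof}

\subsection{Other linear systems.}

The generic member of a complete linear system $|G|$ on $X$ is defined as in Section~2, with $H^0(\sheaf_X(G))$ in
place of $M$.

\begin{corollary}\label{bertini}
Let $f\colon Y\la X$ be an extremal neighborhood and $G$ any Weil divisor on $X$. Then the normalization of the
generic member $T$ of $|G|$ has rational singularities.
\end{corollary}

\begin{proof}
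Choose $\pi\colon W\la Y$ as in the proof of Theorem~\ref{main}, so that in addition $H^0(\sheaf_X(G))$ generates an
invertible sheaf $\mathcal{G}$ on $W$. We omit the subscript $t$. Grauert--Riemenschneider vanishing holds over
three dimensional Cohen--Macaulay klt singularities~\cite{BKR25}, so $R^1\pi_{\ast}\omega_W=0$. Push forward the
sequence
\[
0\la\omega_W\stackrel{s}{\la}\omega_W\otimes\M_W\la\omega_{S_W}\la 0 .
\]
We have $\pi_{\ast}\omega_W=\omega_Y$, and by Theorem~\ref{main} also
$\pi_{\ast}\omega_{S_W}=\omega_{S_Y}=\sheaf_Y/s\omega_Y$. Hence $\pi_{\ast}(\omega_W\otimes\M_W)=\sheaf_Y$. In other
words, $\M_W^{-1}\subset\omega_W$.

Let $\tau$ be the section defining $T$. As in~\eqref{generic}, its zero scheme $T_W$ as a section of $\mathcal{G}$
is a resolution of $T$, and an isomorphism over $T-\{0\}$. Since $X$ is Cohen--Macaulay, $H^1(U,\omega_U)=0$. So
every section of the canonical sheaf of $T-\{0\}$ is the residue of $\sigma/\tau$ for some
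$\sigma\in H^0(U,\omega_U(G))$.

Each product $\sigma s_i$ lies in $H^0(\sheaf_X(G))$, and hence is a section of $\mathcal{G}$. The $s_i$ generate
$\M_W$. Therefore $\sigma$ is a section of $\mathcal{G}\otimes\M_W^{-1}\subset\mathcal{G}\otimes\omega_W$, and the
residue of $\sigma/\tau$ is regular on $T_W$. Thus all canonical forms on $T-\{0\}$ extend to the resolution. By
duality, the normalization of $T$ has rational singularities.
\end{proof}

\subsection{Conic bundles.}

\begin{theorem}\label{conic}
Let $\Sigma$ be the spectrum of a two dimensional regular local ring, and let $g\colon Y\la\Sigma$ be a projective
morphism with one dimensional fibers and $g_{\ast}\sheaf_Y=\sheaf_{\Sigma}$. Suppose that $Y$ is terminal and
Cohen--Macaulay, and that $-K_Y$ is $g$-ample. Then the generic member of $|-K_Y|$ is Du Val.
\end{theorem}

\begin{proof}
Let $\Sigma^{\circ}$ be the punctured spectrum. Its preimage $Y^{\circ}$ is regular. A fiber $F$ over a closed point
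of $\Sigma^{\circ}$ has $-K_Y\cdot F=2$. It cannot be of the form $2E$, since then $E^2+K_Y\cdot E=-1$ would be odd.
So $F$ is reduced with anti-ample dualizing sheaf, and it is a plane conic; cf.~\cite[Lemma 10.6]{Kol13}. Hence
$R^1g_{\ast}\sheaf_Y$ vanishes on $\Sigma^{\circ}$, and $M=H^0(Y,\sheaf_Y(-K_Y))$ generates $\sheaf_Y(-K_Y)$ on
$Y^{\circ}$.

Let $s$ and $S_Y$ be as before. By~\eqref{generic}, $S^{\circ}=S_Y\cap Y^{\circ}_t$ is regular and integral, and it
is finite over $\Sigma_t^{\circ}$. Let $S$ be the normalization of $\Sigma_t$ in the function field of $S^{\circ}$.
It is obtained from $S^{\circ}$ by adding finitely many points. It is Gorenstein, because the residue $\theta$ of
$1/s$ trivializes $\omega_{S^{\circ}}$.

The module $M$ is reflexive over a two dimensional regular local ring, so it is free, and $s$ is part of a basis of
$M_t$. Hence $M_t/(s)$ is free, and it equals the module of its sections over $\Sigma_t^{\circ}$. Since
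$R^1g_{\ast}\sheaf_Y$ vanishes there, this module is $H^0(S^{\circ},\sheaf(-K_Y))$. So every section of $-K_Y$ on
$S^{\circ}$ comes from $M_t$.

This is the claim in the proof of Theorem~\ref{main}. The closed fiber of $g$ has codimension two in $Y$, so the
rest of that proof applies at each closed point of $S$ and shows that $S$ is Du Val. Then $\theta$ is regular on a
resolution of $S_Y$, and $S_Y$ is Du Val as in the proof of Corollary~\ref{gorenstein}.
\end{proof}

\begin{thebibliography}{OWY16}

\bibitem[BKR25]{BKR25} J. Baudin, T. Kawakami, L. R\"osler, \emph{On Grauert--Riemenschneider vanishing for
Cohen--Macaulay schemes of klt-type}, preprint, 2025.

\bibitem[BK23]{BK23} F. Bernasconi, J. Koll\'ar, \emph{Vanishing theorems for threefolds in characteristic $p>5$},
Int. Math. Res. Not. (2023); arXiv:2012.08343.

\bibitem[BMP23]{BMP23} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek,
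\emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic},
Publ. Math. IH\'ES 138 (2023); arXiv:2012.15801.

\bibitem[Bhu25]{Bhu25} S. Bhutani, \emph{On Kawamata--Viehweg vanishing for surfaces of del Pezzo type over
imperfect fields}, arXiv:2509.18397.

\bibitem[Cor95]{Cor95} A. Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom.
4 (1995).

\bibitem[CP19]{CP19} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds},
J. Algebra 529 (2019).

\bibitem[Duc16]{Duc16} T. Ducat, \emph{Divisorial extractions from singular curves in smooth 3-folds},
Internat. J. Math. 27 (2016); arXiv:1403.7614.

\bibitem[HX15]{HX15} C. Hacon, C. Xu, \emph{On the three dimensional minimal model program in positive
characteristic}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Har98]{Har98} N. Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities},
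Adv. Math. 133 (1998).

\bibitem[HW02]{HW02} N. Hara, K.-i. Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log
canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[Kah89]{Kah89} C. Kahn, \emph{Reflexive modules on minimally elliptic singularities}, Math. Ann. 285 (1989).

\bibitem[Kaw03]{Kaw03} M. Kawakita, \emph{General elephants of three-fold divisorial contractions}, J. Amer. Math.
Soc. 16 (2003).

\bibitem[Kaw05]{Kaw05} M. Kawakita, \emph{Three-fold divisorial contractions to singularities of higher indices},
Duke Math. J. 130 (2005).

\bibitem[Kwm94]{Kwm94} Y. Kawamata, \emph{Semistable minimal models of threefolds in positive or mixed
characteristic}, J. Algebraic Geom. 3 (1994).

\bibitem[Kol91]{Kol91} J. Koll\'ar, \emph{Extremal rays on smooth threefolds}, Ann. Sci. \'Ecole Norm. Sup. 24
(1991).

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in
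Mathematics 200, 2013.

\bibitem[KM92]{KM92} J. Koll\'ar, S. Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. 5
(1992).

\bibitem[Kon08]{Kon08} K. Konno, \emph{On the fixed loci of the canonical systems over normal surface
singularities}, Asian J. Math. 12 (2008).

\bibitem[Lip69]{Lip69} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique
factorization}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Mor88]{Mor88} S. Mori, \emph{Flip theorem and the existence of minimal models for 3-folds}, J. Amer. Math.
Soc. 1 (1988).

\bibitem[MP21]{MP21} S. Mori, Yu. Prokhorov, \emph{General elephants for threefold extremal contractions with
one-dimensional fibers: exceptional case}, Sb. Math. 212 (2021); arXiv:2002.10693.

\bibitem[MP24]{MP24} S. Mori, Yu. Prokhorov, \emph{Toward the classification of threefold extremal contractions
with one-dimensional fibers}, arXiv:2410.03165.

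\bibitem[Mur21]{Mur21} T. Murayama, \emph{Relative vanishing theorems for $\mathbb{Q}$-schemes}, arXiv:2101.10397.

\bibitem[Oku17]{Oku17} T. Okuma, \emph{Cohomology of ideals in elliptic surface singularities}, Illinois J. Math.
61 (2017); arXiv:1804.07558.

\bibitem[OWY16]{OWY16} T. Okuma, K.-i. Watanabe, K. Yoshida, \emph{Good ideals and $p_g$-ideals in two-dimensional
normal singularities}, Manuscripta Math. 150 (2016); arXiv:1407.1590.

\bibitem[Pro21]{Pro21} Yu. Prokhorov, \emph{Effective results in the three-dimensional minimal model program},
arXiv:2108.13052.

\bibitem[Rei87]{Rei87} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46
(1987).

\bibitem[ST20]{ST20} K. Sato, S. Takagi, \emph{General hyperplane sections of threefolds in positive
characteristic}, J. Inst. Math. Jussieu 19 (2020); arXiv:1703.00770.

\bibitem[Sch09]{Sch09} K. Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).

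\bibitem[SS10]{SS10} K. Schwede, K. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224
(2010).

\bibitem[Tot24]{Tot24} B. Totaro, \emph{Terminal 3-folds that are not Cohen--Macaulay}, arXiv:2407.02608.

\bibitem[Tzi05]{Tzi05} N. Tziolas, \emph{Three dimensional divisorial extremal neighborhoods}, Math. Ann. 333
(2005).

\end{thebibliography}
\end{document}
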